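\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\aso}{\dim_{\mathrm A}}
\newcommand{\low}{\dim_{\mathrm L}}
\newcommand{\haus}{\dim_{\mathrm H}}
\newcommand{\boxd}{\dim_{\mathrm B}}
\newcommand{\ubox}{\overline{\dim}_{\mathrm B}}
\newcommand{\lbox}{\underline{\dim}_{\mathrm B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Assouad type dimensions of Siegel and Cremer Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Assouad and lower dimensions of the Julia set of a rational map are $\max\{h,d^+\}$ and $\min\{h,d^-\}$. Here $h$ is the Hausdorff dimension, and $d^\pm$ are the extreme dimensions seen when the Julia set is magnified about the postcritical set. Parabolic maps have $d^\pm=1$, which recovers the formulae of Fraser and Stuart. For a quadratic polynomial with a fixed Siegel disc of quadratic irrational rotation number, we show that $d^+$ and $d^-$ both equal the dimension of a self-similar limit set. This determines the Assouad and lower dimensions and shows that the box and Hausdorff dimensions agree. Finally, we prove that every quadratic Julia set with a Cremer cycle has lower dimension $2$. Its Hausdorff dimension and all its Assouad type dimensions are therefore $2$.
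\end{abstract}

\tableofcontents

\section{Introduction}

The Assouad and lower dimensions measure the thickest and the thinnest parts of a set, over all locations and scales. Fraser and Stuart \cite{FS} showed that for a parabolic Julia set of Hausdorff dimension $h$ they are $\max\{1,h\}$ and $\min\{1,h\}$. They drew attention to two problems about irrationally indifferent dynamics. The first is to compute the Assouad dimension in the presence of a rotation domain, for example for the porous Siegel Julia sets of McMullen \cite{McM}. The second is the conjecture that a Julia set with a Cremer point has Hausdorff dimension $2$. They proved the weakest form of this conjecture, namely that the Assouad dimension is $2$.

Our first result extends the parabolic formulae to every rational map with non-empty Fatou set. The number $1$ is replaced by exponents $d^+$ and $d^-$ which depend only on the weak tangents of the Julia set at the postcritical set. The formulae also force the box and Hausdorff dimensions to agree whenever $d^+=d^-$. Equality of these dimensions is known under hypotheses of a different kind: for parabolic maps \cite{DU2}, under a summability condition \cite{GS}, and for Feigenbaum maps \cite{AL}.

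We then address the two problems in the quadratic family. For a Siegel disc of bounded type, $d^\pm$ can be read off at the critical point. If the rotation number is a quadratic irrational, such as the golden mean, then $d^+=d^-$. For Cremer cycles we prove the \emph{strongest} dimensional form of the conjecture: the lower dimension is $2$, with no condition on the rotation number. To our knowledge, even Hausdorff dimension $2$ has appeared in the literature only under arithmetic restrictions. Cheraghi, DeZotti and Yang \cite{CDY} proved it for rotation numbers of high type, and Buff and Ch\'eritat \cite{BC} constructed examples of positive area, see also \cite{QQ}.

The general formulae come from sorting balls into two classes, according to whether the dynamics carries them to a large ball or to a small ball near the postcritical set. The first class is handled by familiar tools: conformal measures, much as in \cite{AL}, and the idea behind Falconer's implicit theorems \cite{Fal}. The Siegel case builds on the geometric and self-similarity theorems of \cite{McM}. In the Cremer case the main step is to show that the basin of infinity is thin near the postcritical set, for every irrational rotation number (Proposition \ref{thin}). For bounded type this follows from McMullen's deep point theorem \cite{McM}, and Dudko, Lim and Lyubich \cite{DLL} prove a closely related statement for limits of renormalisation. We deduce it from the real bounds of Dudko and Lim \cite{DLi}, which belong to the theory begun by Dudko and Lyubich \cite{DL}.

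We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may depend on the map and on parameters already fixed, but not on points or scales. In Theorem \ref{real} and Section \ref{thinproof} we are more specific.

\section{Definitions and background}

\subsection{Dimensions of sets}

Balls are open. For a bounded set $F\subset\C$, let $|F|$ be its diameter and let $M_r(F)$ be the largest cardinality of an $r$-separated subset. The \emph{Assouad dimension} $\aso F$ is the infimum of those $s$ for which
\[
M_r(F\cap B(x,R))\lesssim (R/r)^s\qquad (x\in F,\ 0<r<R\le |F|).
\]
The \emph{lower dimension} $\low F$ is the supremum of those $s$ for which the reverse inequality holds. If $F$ is compact then
\[
\low F\le\haus F\le\lbox F\le\ubox F\le\aso F .
\]
The lower spectrum lies between $\low F$ and $\lbox F$, and the Assouad spectrum lies between $\ubox F$ and $\aso F$. See \cite{Fr} for these facts.

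\subsection{Rational maps and Julia sets}

Let $T$ be a rational map of degree at least $2$ whose Julia set $J$ is not the sphere. We choose coordinates so that $J\subset\C$, and write $h=\haus J$. The \emph{hyperbolic dimension} $\delta\le h$ is the supremum of the Hausdorff dimensions of the hyperbolic subsets of $J$. By \cite{DU1,Prz}, $J$ carries a $\delta$-conformal probability measure $m$. That is, $m(T(A))=\int_A|T'|^\delta\,dm$ whenever $T$ is injective on the Borel set $A$.

Let $X$ be the closure of the union of the forward orbits of $\infty$ and of the critical points, initial points included. We call $X$ the \emph{postcritical set}. Put
\[
M(x,r,\rho)=M_{\rho r}(J\cap B(x,r)).
\]
For $K\ge1$ define
\[
M_K^+(\rho)=\limsup_{r\to0}\ \sup_x M(x,r,\rho),\qquad M_K^-(\rho)=\liminf_{r\to0}\ \inf_x M(x,r,\rho),
\]
where $x$ ranges over the points of $J$ with $\dist(x,X)\le Kr$. The \emph{postcritical dimensions} are
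\[
d^+=\sup_K\ \limsup_{\rho\to0}\frac{\log M_K^+(\rho)}{\log(1/\rho)},\qquad
d^-=\inf_K\ \liminf_{\rho\to0}\frac{\log M_K^-(\rho)}{\log(1/\rho)} .
\]
If $X\cap J=\emptyset$ we set $d^+=0$ and $d^-=2$. Since $r$ tends to zero before $\rho$ does, $d^\pm$ depend only on limits of magnifications of $J$ about points of $X\cap J$.

\subsection{Neutral quadratic polynomials}

For irrational $\alpha\in(0,1)$ let $P=P_\alpha$ be the polynomial $e^{2\pi i\alpha}z+z^2$. Write $c$ for its finite critical point and $v=P(c)$, so that $P(z)-v=(z-c)^2$. Let $p_m/q_m$ be the convergents of $\alpha$, and put $\beta_m=q_m\alpha-p_m$ and $\ell_m=|\beta_m|$. If $\|\cdot\|$ denotes the distance to $\Z$, then $\|j\alpha\|\ge\ell_m$ for $0<j<q_{m+1}$.

For the rest of this subsection $\alpha$ has bounded type. By work of Douady, Ghys, Herman and \'Swi\k{a}tek (see \cite[Section 3]{McM}), the Siegel disc $Z$ is a quasidisc with $c\in\partial Z$. Its linearising map therefore extends to a quasiconformal homeomorphism $\varphi$ of $\C$ with $\varphi(1)=c$. The curve $\gamma(t)=\varphi(e^{2\pi it})$ satisfies $P(\gamma(t))=\gamma(t+\alpha)$, and $X=\partial Z\cup\{\infty\}$. We write $Z'=2c-Z$ for the other preimage of $Z$.

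\begin{thm}[McMullen \cite{McM}]\label{mcm}
Let $\alpha$ have bounded type.
\begin{enumerate}[label=(\roman*)]
\item The Julia set is porous.
\item For every $x\in J$ and $0<r<1$ there are a point $y$ with $|y-x|\lesssim r$ and an iterate $P^k$ which sends $y$ to $c$ and is univalent on a ball about $y$ of radius $\approx r$.
\item Let $\alpha$ be a quadratic irrational, and let $s$ be an even period of its continued fraction. Define $\sigma\in(0,1)$ by $\beta_{m+s}=\sigma\beta_m$ for large $m$. Then there are $\lambda\in\C$ with $0<|\lambda|<1$ and $\eps>0$ such that, as $t\to0$,
\[
\gamma(\sigma t)-c=\lambda(\gamma(t)-c)+O(|\gamma(t)-c|^{1+\eps}).
\]
\end{enumerate}
\end{thm}

The points of $-j\alpha+\Z$, $0\le j<q_{m+1}$, are the \emph{vertices of level $m$}. They cut $\R$ into closed intervals, the \emph{tiles of level $m$}, each of length $\ell_m$ or $\ell_m+\ell_{m+1}$. For an interval $I$ of length at most $1$, let $\mu(I)$ be the harmonic measure of $\gamma(I)$ in $\hat\C\setminus\overline Z$, seen from $\infty$. Let $s_m(x)$ be the largest $\mu$-measure of a tile of level $m$ containing $x$.

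\begin{thm}[Real bounds \cite{DLi}]\label{real}
The following hold for $m\ge10$, with absolute constants.
\begin{enumerate}[label=(\roman*)]
\item Adjacent tiles of level $m$ have comparable $\mu$-measure.
\item A tile of level $m$ has $\mu$-measure comparable to that of the first, and of the last, tile of level $m+1$ inside it.
\item There is an absolute $\vartheta<1$ with $s_{m+j}(x)\lesssim\vartheta^js_m(x)$ for all $j\ge0$. In particular $s_m(x)\lesssim\vartheta^m$.
\item If $x\in I$ and $\ell_m\le|I|\le2\ell_m$, then $\mu(I)\approx s_m(x)$.
\end{enumerate}
\end{thm}

Parts (i) and (ii) are \cite[Theorem 3.2]{DLi}, in the form given in \cite[Theorem 3.1]{GHP}. Parts (iii) and (iv) are consequences of these, see \cite[(3.4) and Lemma 4.3(i)]{GHP}.

\section{Main results}

We begin with the general formulae.

\begin{thm}\label{general}
Let $T$ be a rational map of degree at least $2$ whose Julia set $J$ is not the sphere. Then
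\begin{enumerate}[label=(\roman*)]
\item $\aso J=\max\{h,d^+\}=\max\{\delta,d^+\}$.
\item $\low J=\min\{h,d^-\}=\min\{\ubox J,d^-\}$.
\item If $h<d^-$ or $h\ge d^+$, then $\boxd J$ exists and equals $h$. In particular this holds if $d^+=d^-$.
\end{enumerate}
\end{thm}

We prove Theorem \ref{general} in Section \ref{generalproof}. To illustrate it, suppose that $J$ contains a parabolic point but no critical point. Then $X$ accumulates on $J$ only at parabolic points, along attracting directions. By the Leau--Fatou flower theorem, magnifications of $J$ about such a point converge to the union of the repelling rays. Hence $d^\pm=1$, and we recover both \cite[Theorem 3.2(i),(ii)]{FS} and the equality $\boxd J=h$ of \cite{DU2}, without a global measure formula.

For Siegel discs the finite union of rays is replaced by a fractal. Put
\[
n^+(\rho)=\limsup_{R\to0}M(c,R,\rho),\qquad n^-(\rho)=\liminf_{R\to0}M(c,R,\rho).
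\]

\begin{thm}\label{siegel}
Let $J$ be the Julia set of $P_\alpha$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha$ has bounded type, then $1\le d^-\le d^+<2$ and
\[
d^+=\limsup_{\rho\to0}\frac{\log n^+(\rho)}{\log(1/\rho)},\qquad d^-=\lim_{\rho\to0}\frac{\log n^-(\rho)}{\log(1/\rho)}.
\]
\item If $\alpha$ is a quadratic irrational, then $\lambda^{-n}(J-c)$ converges locally in the Hausdorff topology to a closed set $E=\lambda E$. The box dimension $d$ of $E\cap B(0,1)$ exists, and
\[
\boxd J=h,\qquad \aso J=\max\{h,d\},\qquad \low J=\min\{h,d\}.
\]
\end{enumerate}
\end{thm}

We prove Theorem \ref{siegel} in Section \ref{siegelproof}. In case (ii), as for parabolic maps, the lower, Hausdorff and Assouad dimensions take at most two values. Moreover, the Assouad spectrum is constant if $h\ge d$, and the lower spectrum is constant if $h\le d$.

\begin{thm}\label{cremer}
If a quadratic polynomial has a Cremer periodic point, then its Julia set satisfies $\low J=2$. Consequently its Hausdorff, packing, box and Assouad dimensions, and its lower and Assouad spectra, all equal $2$.
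\end{thm}

We prove Theorem \ref{cremer} in Section \ref{cremerproof}. It says that for every $\eps>0$, at least $C_\eps^{-1}(R/r)^{2-\eps}$ balls of radius $r$ are needed to cover the part of $J$ in \emph{any} ball of radius $R\le|J|$ centred on $J$. Both applications use the following result, proved in Section \ref{thinproof}.

\begin{prop}\label{thin}
Let $\alpha$ be irrational and let $\eta>0$. There is $r_0>0$ such that the basin of infinity of $P_\alpha$ contains no ball $B(z,\eta r)$ with $0<r<r_0$ and $\dist(z,X)\le r$.
\end{prop}

Several questions are not settled here. Theorem \ref{general} is informative only when the tangents at $X$ can be identified, and it is of no help if a critical orbit is dense in $J$. We do not compute $d^\pm$ for Herman rings, nor decide which of $h$ and $d$ is larger in Theorem \ref{siegel}. We also prove nothing about the area of Cremer Julia sets, or about Cremer points in higher degree.

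\section{General rational maps: proof of Theorem \ref{general}}\label{generalproof}

\subsection{Preliminary estimates}

By the Koebe theorems there is an absolute constant $L\ge2$ with the following property. If $g$ is holomorphic and injective on $B(x,Lr)$, and $y=g(x)$ and $s=r|g'(x)|$, then $g(B(x,r))\supset B(y,s/4)$ and
\begin{equation}\label{koebe}
\frac{s}{2r}|z-w|\le|g(z)-g(w)|\le\frac{2s}{r}|z-w|\qquad(z,w\in B(x,r)).
\end{equation}
If $g$ is an iterate of $T$, then complete invariance of $J$ gives
\begin{equation}\label{transfer}
M(y,s/4,8\rho)\le M(x,r,\rho)\le M(y,2s,\rho/4).
\end{equation}
Choose $r_1>0$ such that $T$ has no pole within distance $r_1$ of $J$, and put $\tau(y)=\min\{r_1,\dist(y,X)\}$.

\begin{lem}\label{model}
There is $K\ge1$ with the following property. For all $x\in J$ and $0<r\le|J|$ there is $n\ge0$ such that $T^n$ is holomorphic and injective on $B(x,Lr)$, and $y=T^n(x)$ and $s=r|(T^n)'(x)|$ satisfy $\tau(y)\le Ks$ and $s\lesssim1$.
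\end{lem}

\begin{proof}
Since $X$ contains the critical points, there is $a\in(0,1)$ such that $T$ is injective on $B(y,a\tau(y))$ for every $y\in J$. Put $K=4L/a$, $y_j=T^j(x)$ and $s_j=r|(T^j)'(x)|$.

Suppose that $Ks_i<\tau(y_i)$ for all $i\le j$. The ball $B(y_j,\tau(y_j))$ misses $X$, so it carries a holomorphic inverse branch of $T^j$ sending $y_j$ to $x$. By the one-quarter theorem, this branch maps $B(y_j,a\tau(y_j))$ onto a set containing $B(x,aKr/4)=B(x,Lr)$. Hence $T^{j+1}$ is holomorphic and injective on $B(x,Lr)$. Also $s_{j+1}\le r_1\max_J|T'|$.

If this held for all $j$, then by \eqref{koebe} the iterates would be uniformly bounded on $B(x,r)$, contradicting $x\in J$. Let $n$ be the first index with $Ks_n\ge\tau(y_n)$.
\end{proof}

Given $0<\eps<r_1/K$, call $B(x,r)$ \emph{$\eps$-deep} if $s<\eps$ in Lemma \ref{model}, and \emph{$\eps$-shallow} otherwise. For a deep ball, $\dist(y,X)\le Ks$. So \eqref{transfer} shows that, for each fixed $\rho$ and all sufficiently small $\eps$,
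\begin{equation}\label{deep}
M^-_{4K}(8\rho)\le M(x,r,\rho)\le M^+_{4K}(\rho/4)\qquad\text{if $B(x,r)$ is $\eps$-deep}.
\end{equation}
Here we used that $M$ takes integer values. If $X\cap J=\emptyset$, there are no deep balls for small $\eps$.

\begin{lem}\label{shallow}
For each $\eps$ there is $C_\eps\ge1$ with the following property. If $B(x,r)$ is $\eps$-shallow, then some iterate of $T$ maps $J\cap B(x,r)$ onto $J$ with Lipschitz constant at most $C_\eps/r$. Moreover $m(B(x,r))\ge C_\eps^{-1}r^\delta$.
\end{lem}

\begin{proof}
By compactness there is $N=N(\eps)$ such that $T^N(J\cap B(y,\eps/4))=J$ for all $y\in J$. The first claim holds for $g=T^{N+n}$ by \eqref{koebe}, because $T^N$ is Lipschitz on $J$ and $s\lesssim1$. Conformality then gives
\[
1=m(J)\le\int_{B(x,r)}|g'|^\delta\,dm\lesssim r^{-\delta}m(B(x,r)).\qedhere
\]
\end{proof}

\subsection{Assouad dimension: proof of Theorem \ref{general} part (i)}

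The definitions give $\aso J\ge\max\{h,d^+\}\ge\max\{\delta,d^+\}$. Fix $t>\max\{\delta,d^+\}$. By \eqref{deep} we may choose $\rho\in(0,1)$, and then $\eps$, so that
\begin{equation}\label{half}
M(x,r,\rho)\le\rho^{-t}/2\qquad\text{for every deep ball $B(x,r)$.}
\end{equation}

We first bound the box dimension. Let $E_k$ be a maximal $u_k$-separated subset of $J$, where $u_k=\rho^k|J|$. The balls $B(x,u_k)$, $x\in E_k$, cover $J$ with bounded overlap. By Lemma \ref{shallow} the number of shallow ones is $\lesssim u_k^{-\delta}$, and each contains $\lesssim1$ points of $E_{k+1}$. Each deep one contains at most $\rho^{-t}/2$ points of $E_{k+1}$. Thus
\[
u_{k+1}^t\,\#E_{k+1}\le\tfrac12u_k^t\,\#E_k+Cu_k^{t-\delta}.
\]
It follows that $M_u(J)\lesssim u^{-t}$ for $0<u\le|J|$.

Now let $A_k$ be the supremum of $\rho^{tk}M(x,r,\rho^k)$ over $x\in J$ and $0<r\le|J|$. Clearly $A_0<\infty$. If $B(x,r)$ is shallow, then \eqref{transfer} gives
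\[
M(x,r,\rho^k)\le M_{\eps\rho^k/2}(J)\lesssim\rho^{-tk}.
\]
If it is deep, then by \eqref{half} the set $J\cap B(x,r)$ is covered by at most $\rho^{-t}/2$ balls of radius $\rho r$ centred in $J$. In that case $\rho^{tk}M(x,r,\rho^k)\le A_{k-1}/2$. Therefore $A_k\le\max\{C,A_{k-1}/2\}$, the sequence $A_k$ is bounded, and $\aso J\le t$.

\subsection{Lower dimension: proof of Theorem \ref{general} parts (ii) and (iii)}

The definitions give $\low J\le\min\{h,d^-\}\le\min\{\ubox J,d^-\}$. Fix $0<t<\min\{\ubox J,d^-\}$, noting that there is nothing to prove if this minimum is zero. We claim that there are $\rho_1,\rho_2\in(0,1/2)$ such that every ball $B(x,r)$, with $x\in J$ and $r\le|J|$, contains at least $\rho_i^{-t}$ disjoint balls of radius $\rho_ir$ centred in $J$, for $i=1$ or $i=2$.

By \eqref{deep} we may choose $\rho_1$, and then $\eps$, so that $M(x,r/2,4\rho_1)\ge\rho_1^{-t}$ whenever $B(x,r/2)$ is deep. This proves the claim in that case. Since $t<\ubox J$, there is $\rho_2\in(0,1/2)$ such that $J$ has a $4C_\eps\rho_2$-separated subset with at least $\rho_2^{-t}$ points. If $B(x,r/2)$ is shallow, Lemma \ref{shallow} lifts this set to a $2\rho_2r$-separated subset of $J\cap B(x,r/2)$. The claim follows.

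Let $\rho_*=\min\{\rho_1,\rho_2\}$ and $0<u<r$. Starting from $B(x,r)$, apply the claim repeatedly to every ball of radius at least $u/\rho_*$. The sum of the $t$th powers of the radii never decreases. We finish with disjoint balls inside $B(x,r)$, centred in $J$, with radii in $[u,u/\rho_*)$. Hence
\[
M_u(J\cap B(x,r))\ge(\rho_*r/u)^t,
\]
so $\low J\ge t$. This proves (ii).

If $h<d^-$, then (ii) gives $\min\{\ubox J,d^-\}=h$, so $\ubox J=h$. If $h\ge d^+$, then (i) gives $\ubox J\le\aso J=h$. This proves (iii).

\section{The basin of infinity: proof of Proposition \ref{thin}}\label{thinproof}

We approximate $\alpha$ by a number $\omega$ of bounded type. Until Section \ref{limit}, the notation of Section 2.3 refers to $P=P_\omega$. A large absolute constant $m_0\ge10$ will be fixed in Lemma \ref{twin}, and we require $\omega$ to have the same first $m_0+3$ partial quotients as $\alpha$. The constants in Lemmas \ref{vertex} and \ref{twin} are absolute. Later constants may depend on these partial quotients, but not otherwise on $\omega$.

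\subsection{External coordinates}

Let $\HH$ be the upper half-plane. In this section, distances between points of $\HH$ are hyperbolic unless written as moduli. Let $\Omega=\C\setminus\overline Z$, and let $\Pi\colon\HH\to\Omega$ be the universal covering with deck group $\Z$, extended continuously to $\R$. Then $2\pi\im w$ is the Green function of $\Omega$ at $\Pi(w)$, with pole at $\infty$. There is a monotone homeomorphism $\xi$ of $\R$ with $\Pi\circ\xi=\gamma$, and $|\xi(I)|=\mu(I)$. Put
\[
z_m(x)=\xi(x)+is_m(x),\qquad V_m=\{\xi(x)+iy: x\in\R,\ 0<y\le s_m(x)\}.
\]
By Theorem \ref{real}, $z_m(x)$ and $z_m(x')$ are a bounded distance apart if $|x-x'|\le2\ell_m$. Also, every point of $\partial V_m\cap\HH$ is a bounded distance from some $z_m(x)$.

The map $P^k\colon P^{-k}(\Omega)\to\Omega$ is an unbranched covering of punctured discs. So the sets $W_k=\Pi^{-1}(P^{-k}(\Omega))$ are decreasing simply connected domains, and there are conformal isomorphisms $G_k\colon W_k\to\HH$ with $\Pi\circ G_k=P^k\circ\Pi$. These are unique up to adding an integer. Comparing the Green functions of $\Omega$ and $P^{-1}(\Omega)$ gives
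\begin{equation}\label{double}
\im G_1(w)\le2\im w .
\end{equation}
Let $D_k(w)\ge1$ be the ratio of the hyperbolic densities of $W_k$ and $\HH$ at $w$. This is the hyperbolic derivative of $G_k$, so it is multiplicative along orbits. By the Schwarz lemma, for each $R$ there is $\eps(R)>0$ such that
\begin{equation}\label{schwarz}
D_k(w)\le1+\eps(R)\quad\Longrightarrow\quad\dist(w,\HH\setminus W_k)>R .
\end{equation}

Call an open interval $I$ \emph{$k$-free} if it misses $j\omega+\Z$ for $1\le j\le k$. Then $\gamma(I)$ contains no critical value of $P^k$. The local inverses of $P^k$ which preserve $\partial Z$ send the exterior of $Z$ to the exterior. So there is an integer $n$ such that $F=G_k^{-1}(\cdot+n)$ extends continuously to $\xi(I)$ with
\[
F(\xi(x))=\xi(x-k\omega)\qquad(x\in I).
\]
By reflection, $F$ is univalent on $(\C\setminus\R)\cup\xi(I)$. We call $F$ the \emph{branch} of $(I,k)$; compare \cite[Lemma 2.4]{BT}.

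Call $x$ \emph{$m$-regular} if $x\in j\omega+\Z$ for some $-q_{m+1}<j\le q_{m+1}$. For each $n\ge m$, such a point is either a vertex of level $n$, or lies at distance $\ell_{n+1}$ from a vertex in $(j-q_{n+1})\omega+\Z$. Theorem \ref{real}(i),(ii) therefore gives
\begin{equation}\label{regular}
s_{n+1}(x)\approx s_n(x)\qquad(n\ge m).
\end{equation}

\begin{lem}\label{vertex}
Let $m\ge10$. Suppose that $I=(x-\ell_m,x+\ell_m)$ is $k$-free, and that $x$ and $x'=x-k\omega$ are $m$-regular. If $F$ is the branch of $(I,k)$, then $\dist(F(z_m(x)),z_m(x'))\lesssim1$.
\end{lem}

\begin{proof}
By Theorem \ref{real}(iv), $F$ is univalent on a disc about $\xi(x)$ of radius $\approx s_m(x)$. By Theorem \ref{real}(iii),(iv) there is an absolute $j$ such that $\xi([x,x+\ell_{m+j}])$ lies in the concentric disc of half the radius. The Koebe theorem and \eqref{regular} give
\[
F'(\xi(x))\approx\frac{s_{m+j}(x')}{s_{m+j}(x)}\approx\frac{s_m(x')}{s_m(x)} .
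\]
So for a small absolute $a>0$, the point $F(\xi(x)+ias_m(x))$ is a bounded distance from $z_m(x')$. The lemma follows, since $F$ does not increase distances in $\HH$.
\end{proof}

Let $F_+$ and $F_-$ be the branches of $((\omega,\omega+1),1)$ and $((\omega-1,\omega),1)$.

\begin{lem}\label{twin}
There is an absolute $m_0\ge10$ such that $\dist(z_m(0),\HH\setminus W_1)\lesssim1$ for all $m\ge m_0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{vertex} with $k=1$ and $x=\omega\pm\ell_m$. It shows that both points $w_\pm=F_\pm(z_m(\omega))$ are a bounded distance from $z_m(0)$.

We have $F_+=F_-(\cdot+n)$ for an integer $n$, and $n\ne0$. Indeed, otherwise the common branch would extend across $\xi(\omega)$, and $W_1$ would contain a half-disc centred at $\xi(0)$. This is impossible because $Z'\subset\Omega$ accumulates at $c$.

The distance between $w_+$ and $w_-$ in the hyperbolic metric of $W_1$ is therefore $\dist(z_m(\omega),z_m(\omega)+n)$. This tends to infinity with $m$, uniformly in $\omega$, since $s_m(\omega)\lesssim\vartheta^m$. Their distance in $\HH$ stays bounded. So for large $m$, the $1$-neighbourhood of the $\HH$-geodesic segment joining them is not contained in $W_1$.
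\end{proof}

\subsection{Orbits with little expansion}

\begin{lem}\label{step}
There is a constant $C$ such that, for $m\ge m_0$ and $w\in V_m\cap W_1$, either $\dist(w,\HH\setminus W_1)\le C$ or $\dist(G_1(w),V_m)\le C$.
\end{lem}

\begin{proof}
Write $w=\xi(x)+iy$. By periodicity and symmetry we may assume $0\le x\le1/2$. By \eqref{regular}, every point $\xi(0)+iy'$ with $0<y'\lesssim1$ is a bounded distance from some $z_j(0)$ with $j\ge m_0$. By Lemma \ref{twin}, the first alternative therefore holds whenever $|\xi(x)-\xi(0)|\lesssim y$, and in particular if $x=0$.

Let $x>0$. If $x\le\ell_{m_0+1}$, define $n$ by $\ell_{n+1}<x\le\ell_n$ and put $A=[\ell_{n+1},2\ell_n]$. Otherwise put $n=m_0$ and $A=[\ell_{m_0+1},3/4]$. In both cases Theorem \ref{real} and \eqref{regular} give
\[
\mu(A)\approx s_n(0),\qquad \mu(A+\omega)\approx s_n(\omega),
\]
and show that both components of $(\omega,\omega+1)\setminus(A+\omega)$ have measure $\gtrsim s_n(\omega)$. When $n=m_0$ all of these quantities are $\approx1$. By the Koebe theorem,
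\begin{equation}\label{ratio}
F_+'\approx\frac{s_n(0)}{s_n(\omega)}\quad\text{on }\xi(A+\omega),
\end{equation}
and $F_+^{-1}$ is univalent on a disc about $\xi(x)$ of radius $\approx s_n(0)$.

Fix a small constant $a>0$. If $y>as_n(0)$, then $|\xi(x)-\xi(0)|\lesssim s_n(0)\lesssim y$ and we are done. If $y\le as_n(0)$, then $F_+^{-1}(w)$ is a bounded distance from $\xi(x+\omega)+iy'$, where $y'=ys_n(\omega)/s_n(0)$. Since $F_+^{-1}(w)$ is an integer translate of $G_1(w)$, it remains to check that $y'\lesssim s_m(x+\omega)$.

If $m\ge n$, then $[x,x+\ell_m]\subset A$. By \eqref{ratio} and Theorem \ref{real}(iv),
\[
s_m(x+\omega)\approx s_m(x)\frac{s_n(\omega)}{s_n(0)}\ge y'.
\]
If $m<n$, then $x\le\ell_m$, so $y'\lesssim s_n(\omega)\lesssim s_m(\omega)\approx s_m(x+\omega)$.
\end{proof}

\begin{lem}\label{stretch}
There is $\eps_0>0$ such that, if $m\ge m_0$, $w\in V_m\cap W_N$ and $D_N(w)\le1+\eps_0$, then $\im G_N(w)\lesssim\vartheta^m$.
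\end{lem}

\begin{proof}
Let $\eps_0=\eps(R)$ for a large constant $R$, and put $w_j=G_j(w)$. By multiplicativity and \eqref{schwarz},
\begin{equation}\label{far}
B_{\HH}(w_j,R)\subset W_{N-j}\qquad(0\le j\le N).
\end{equation}
If $w_N\in V_m$ there is nothing to prove. Otherwise let $j\ge1$ be the first index with $w_j\notin V_m$. For large $R$, \eqref{far} excludes the first alternative of Lemma \ref{step} for $w_{j-1}$. So $w_j$ is a bounded distance from $V_m$, and hence from $\partial V_m\cap\HH$. It is therefore a bounded distance from $z_m(x_0)$ for some vertex $x_0$ of level $m$. After an integer translation, $x_0=-k\omega$ with $0\le k<q_{m+1}$.

For $0\le i\le k$ put $x_i=x_0+i\omega$. This point is $m$-regular. The interval $(x_i-\ell_m,x_i+\ell_m)$ is $i$-free, because $\|l\omega-x_i\|=\|(l+k-i)\omega\|\ge\ell_m$ for $1\le l\le i$. Let $F_i$ be the corresponding branch. Lemma \ref{vertex} gives
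\begin{equation}\label{close}
\dist(F_i(z_m(x_i)),w_j)\le C_1\qquad(0\le i\le k),
\end{equation}
where $C_1$ does not depend on $R$.

Now $x_k=0$, and $F_k$ maps $\HH\setminus W_1$ into $\HH\setminus W_{k+1}$. By Lemma \ref{twin}, $\dist(w_j,\HH\setminus W_{k+1})\le C_2$, where $C_2$ does not depend on $R$. Take $R>2C_1+C_2$. Then \eqref{far} forces $i=N-j$ to be at most $k$. By \eqref{far} and \eqref{close}, the points $w_j$ and $F_i(z_m(x_i))$ are a bounded distance apart in the hyperbolic metric of $W_i$. Applying $G_i$, we see that $w_N$ is a bounded distance from an integer translate of $z_m(x_i)$. Hence $\im w_N\lesssim s_m(x_i)\lesssim\vartheta^m$.
\end{proof}

\begin{lem}\label{bounded}
For each $A\ge1$ there is $y>0$ such that the following holds for all $\omega$ of bounded type sufficiently close to $\alpha$. If $w\in W_N$, $\im w\le y$ and $D_N(w)\le A$, then $\im G_N(w)\le1$.
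\end{lem}

\begin{proof}
Split the orbit greedily into blocks. Each block consists of a segment with hyperbolic derivative at most $1+\eps_0$, followed by at most one further step. Every block but the last has derivative greater than $1+\eps_0$. So the number of blocks is at most $n=1+\lceil\log A/\log(1+\eps_0)\rceil$.

For fixed $m$, the number $q_{m+1}$ of tiles modulo $1$ is the same for all $\omega$ near $\alpha$. These tiles have total measure $1$. By Theorem \ref{real}(i), each has measure at least some $\eta_m>0$ independent of $\omega$, and so $\{0<\im w\le\eta_m\}\subset V_m$.

By Lemma \ref{stretch} and \eqref{double}, a block starting at height at most $\eta_m$ ends at height $\lesssim\vartheta^m$. Thus for every $Y>0$ there is $Y'\in(0,Y]$ such that a block starting at height at most $Y'$ ends at height at most $Y$. Apply this $n$ times, beginning with $Y=1$.
\end{proof}

\subsection{Passing to the limit}\label{limit}

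Suppose that $B(z,\eta r)$ lies in the basin of infinity of $P_\alpha$, that $\dist(z,X)\le r$, and that $r<1/100$. Take $\omega$ of bounded type close to $\alpha$. Then $B(z,\eta r/2)$ lies in the basin of infinity of $P_\omega$. Also $\dist(z,\overline Z)\le2r$, since each point of the critical orbit moves continuously with the parameter.

The continuum $\overline Z$ contains $0$ and $c$, so its diameter is at least $1/2$. The Koebe theorem now gives two estimates with absolute constants: the hyperbolic density of $\Omega$ at $z$ is $\gtrsim1/r$, and $\im w\lesssim\sqrt r$ if $\Pi(w)=z$.

Every $P_\omega^{-N}(\Omega)$ contains $B(z,\eta r/2)$, so its hyperbolic density at $z$ is $\lesssim1/(\eta r)$. Hence $D_N(w)\le A$ for all $N$, where $A$ depends only on $\eta$. The orbit of $z$ escapes, so $\im G_N(w)\to\infty$. Lemma \ref{bounded} gives $\im w>y$, where $y$ depends only on $\alpha$ and $\eta$. Therefore $r\gtrsim y^2$, which proves Proposition \ref{thin}.

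\section{Siegel discs: proof of Theorem \ref{siegel}}\label{siegelproof}

\subsection{Preliminary estimates}

Let $\alpha$ have bounded type, and put $b(t,\ell)=|\gamma(t+\ell)-\gamma(t)|$. The next lemma is a version of the approximate rotations used in \cite[Section 3]{McM}.

\begin{lem}\label{rotate}
There is $a>0$ with the following property. Let $t\in\R$ and $0<\ell\le1/8$, and let $k\ge0$ be least with $\|t+k\alpha\|\le\ell$. Then $P^k$ is univalent on $B=B(\gamma(t),ab(t,\ell))$, the set $P^k(B\setminus\overline Z)$ misses $\overline Z$, and
\[
|(P^k)'(\gamma(t))|\approx b(0,\ell)/b(t,\ell).
\]
\end{lem}

\begin{proof}
Put $t'=t+k\alpha$. For $1\le j\le k$ we have $\|t'-j\alpha\|=\|t+(k-j)\alpha\|>\ell$. So the Jordan domain $V=\varphi(B(e^{2\pi it'},\ell))$ contains no critical value of $P^k$. Let $F$ be the inverse branch of $P^k$ on $V$ which sends $\gamma(t')$ to $\gamma(t)$. On the connected set $V\cap\overline Z$ it agrees with the inverse of $P^k|_{\overline Z}$.

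By quasisymmetry, $V$ contains a ball about $\gamma(t')$ of radius $\approx b(t',\ell)\approx b(0,\ell)$. For a small constant $a'>0$, the point $\gamma(t'+a'\ell)$ lies in the concentric ball of half the radius, and $F$ sends it to $\gamma(t+a'\ell)$. The Koebe theorem and quasisymmetry give $|F'(\gamma(t'))|\approx b(t,\ell)/b(0,\ell)$. The one-quarter theorem completes the proof.
\end{proof}

\subsection{Bounded type: proof of Theorem \ref{siegel} part (i)}

Fix $K\ge1$. Let $x\in J$ satisfy $\dist(x,\partial Z)\le Kr$, where $r$ is small.

For an upper bound, choose $t$ with $|x-\gamma(t)|\le Kr$, and choose $\ell$ with $ab(t,\ell)=L(K+1)r$. Lemma \ref{rotate} and \eqref{koebe} give
\[
M(x,r,\rho)\le M(c,R,\rho/C_K)
\]
for some $R\approx b(0,\ell)$, where $C_K$ depends only on $K$ and $\alpha$. Moreover $R\to0$ uniformly as $r\to0$. Thus
\begin{equation}\label{upper}
n^+(\rho)\le M_K^+(\rho)\le n^+(\rho/C_K).
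\end{equation}

For a lower bound, apply Theorem \ref{mcm}(ii) with a small fixed multiple of $r$ in place of $r$. We obtain a ball $B(y,r')\subset B(x,r)$ with $r'\approx r$, and an iterate $P^k$ which is univalent on $B(y,Lr')$ and sends $y$ to $c$. Put $R=r'|(P^k)'(y)|/4$. By \eqref{transfer},
\[
M(x,r,\rho)\ge M(c,R,C\rho),
\]
where $C$ \emph{does not depend on $K$}. Again $R\to0$ uniformly as $r\to0$. Indeed, if $R$ is bounded below, then $B(c,R)$ contains a ball of radius $\gtrsim R$ in the basin of infinity. Its pullback contains a ball of radius $\gtrsim r$ inside $B(x,r)$, which Proposition \ref{thin} forbids for small $r$. Thus
\begin{equation}\label{lower}
n^-(C\rho)\le M_K^-(\rho)\le n^-(\rho).
\end{equation}

Next take $\rho,\rho'\in(0,1)$, a small $R$, and a $\rho R$-separated subset of $J\cap B(c,R)$. Apply \eqref{lower}, with $K=4/\rho$, to the ball of radius $\rho R/4$ about each of its points. Each such ball contains a $\rho\rho'R/4$-separated subset of $J$ with at least $n^-(C\rho')$ points. The union of these sets is $\rho\rho'R/4$-separated and lies in $B(c,2R)$. Hence
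\[
n^-(\rho\rho'/8)\ge n^-(\rho)\,n^-(C\rho').
\]
So the monotone function $\rho\mapsto n^-(8C\rho)$ is supermultiplicative for small $\rho$, and $\log n^-(\rho)/\log(1/\rho)$ converges as $\rho\to0$. Together with \eqref{upper} and \eqref{lower}, this gives the formulae for $d^\pm$.

Finally, $d^-\ge1$ because $J$ is connected. Also $d^+\le\aso J<2$, because porous subsets of the plane have Assouad dimension less than $2$ \cite{Luu}.

\subsection{Quadratic irrationals: proof of Theorem \ref{siegel} part (ii)}

Let $\sigma$ and $\lambda$ be as in Theorem \ref{mcm}(iii). We use a subscript $n$ for objects written in the coordinate $\lambda^{-n}(z-c)$. In particular $J_n=\lambda^{-n}(J-c)$, the Siegel disc is $Z_n$, its other preimage is $-Z_n$, and $\Omega_n=\C\setminus\overline{Z_n}$. Put $\Gamma_n(t)=\lambda^{-n}(\gamma(\sigma^nt)-c)$.

By Theorem \ref{mcm}(iii), $\Gamma_n$ converges locally uniformly to a quasisymmetric embedding $\Gamma\colon\R\to\C$ with $\Gamma(0)=0$. By compactness of quasiconformal maps, $Z_n$ and $\Omega_n$ converge to the two quasidiscs $Z_\infty$ and $\Omega_\infty$ bounded by $\Gamma(\R)$. The hyperbolic metrics of $\Omega_n$ converge locally uniformly to that of $\Omega_\infty$, whose distance function we denote by $\varrho$.

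McMullen \cite{McM} proves that the rescaled return maps converge. We need the corresponding statement for the Julia set, and include a proof.

\begin{lem}\label{converge}
The sets $J_n$ converge locally in the Hausdorff topology.
\end{lem}

\begin{proof}
\emph{Step 1: limits of return maps.} The first return map of the rotation to the interval between $\beta_m$ and $\beta_{m+1}$ consists of the translations by $\beta_m$ and $\beta_{m+1}$. For large $m$, multiplication by $\sigma$ conjugates it to the corresponding map for $m+s$. Consequently, given $t\in\R$ and $\ell>0$, the orbit of $\sigma^nt$ first enters $[-\sigma^n\ell,\sigma^n\ell]$ at a point $\sigma^nt'$, where $t'$ is independent of $n$ for large $n$.

Let $g_n$ be the iterate of $P_n$ realising this first entry. By Lemma \ref{rotate}, the $g_n$ are locally uniformly bounded on $B(\Gamma(t),a|\Gamma(t+\ell)-\Gamma(t)|)$. They satisfy $g_n(\Gamma_n(t+u))=\Gamma_n(t'+u)$. By the identity theorem the \emph{whole sequence} converges on this ball, to a univalent map $g$.

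Similarly, let $\tilde g_n$ be the iterate of $P_n$ realising the first \emph{return} of $0$ to $[-\sigma^n\tilde\ell,\sigma^n\tilde\ell]$, where $\tilde\ell>0$. Apply Lemma \ref{rotate} with $t=\alpha$, and note that $P(z)-v=(z-c)^2$ gives $b(\alpha,\ell)=b(0,\ell)^2$. It follows that the $\tilde g_n$ are locally uniformly bounded on $B(0,\sqrt a\,|\Gamma(\tilde\ell)|)$. As before, the whole sequence converges there to a non-constant map $\tilde g$. This ball can be made arbitrarily large by increasing $\tilde\ell$.

\emph{Step 2: a bounded discrepancy.} Let $E$ and $E'$ be limits of $J_n$ along two subsequences. Both contain $\pm\Gamma(\R)$ and miss $\pm Z_\infty$. Put
\[
D=\sup_{z\in E\cap\Omega_\infty}\varrho(z,E'\cap\Omega_\infty).
\]
It suffices to prove that $D=0$. Indeed, then $E\subset E'$, and the roles of $E$ and $E'$ can be exchanged.

Fix $z\in E\cap\Omega_\infty$, and let $\Gamma(t)$ be a nearest point of $\Gamma(\R)$ to $z$. Choose $\ell$ with
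\[
a|\Gamma(t+\ell)-\Gamma(t)|=4L|z-\Gamma(t)|,
\]
and take $g$ from Step 1. Then $g(z)\in E$. Lemma \ref{rotate} and \eqref{koebe} give
\[
|g(z)|\lesssim|\Gamma(\ell)|\lesssim\dist(g(z),Z_\infty).
\]
The quasidisc $Z_\infty$ contains a ball of radius $\approx|g(z)|$ within distance $|g(z)|$ of $0$. Its reflection in $0$ lies in $-Z_\infty\subset\Omega_\infty$. Since $\Omega_\infty$ is a quasidisc, $g(z)$ is within bounded $\varrho$-distance of the centre of the reflected ball. As $g(z)\notin-Z_\infty$, we obtain
\begin{equation}\label{neartwin}
\varrho\big(g(z),(-\Gamma(\R))\cap\Omega_\infty\big)\le C_0,
\end{equation}
where $C_0$ is independent of $z$.

For large $n$ there is therefore a path in $\Omega_n$, of hyperbolic length at most $C_0+1$, from $g_n(z)$ to $-\partial Z_n\subset J_n$. Paths in $\Omega_n$ lift under iterates of $P_n$, and lifting does not increase hyperbolic length. So $z$ is within distance $C_0+1$ of $J_n$ in $\Omega_n$. Letting $n\to\infty$ along the second subsequence gives $D\le C_0+1$.

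\emph{Step 3: contraction.} Choose $\tilde g$ defined near $g(z)$. Put $H_n=\tilde g_n\circ g_n$ and $H=\tilde g\circ g$. Then $H_n\to H$ near $z$ along the whole sequence, and $H(z)\in E$. If $H(z)\in\Gamma(\R)$, Hurwitz's theorem gives points $z_n\to z$ with $H_n(z_n)\in\partial Z_n$. These points lie in $J_n$, so $z\in E'$.

Otherwise $H(z)\in E\cap\Omega_\infty$. Let $0<\eps<1$. For large $n$ in the second subsequence, there is a path in $\Omega_n$ of length at most $D+\eps$ from $H_n(z)$ to $J_n$. Lift it under $\tilde g_n$ to a path starting at $g_n(z)$. By \eqref{neartwin}, the lifted path stays within distance $2C_0+3$ of $-\overline{Z_n}$. By the Schwarz lemma, along this path the hyperbolic density of $\Omega_n$ is at most $\kappa$ times that of $P_n^{-1}(\Omega_n)=\Omega_n\setminus(-\overline{Z_n})$, where $\kappa<1$ depends only on $C_0$. Since $\tilde g_n$ is a positive iterate of $P_n$, the lifted path has length at most $\kappa(D+\eps)$.

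Lift once more, under $g_n$, to a path from $z$ to $J_n$. Letting $n\to\infty$ and then $\eps\to0$ gives $\varrho(z,E'\cap\Omega_\infty)\le\kappa D$. Hence $D\le\kappa D$, and $D=0$.
\end{proof}

Let $E$ be the limit. Since $J_{n+1}=\lambda^{-1}J_n$, we have $E=\lambda E$. Every small radius lies between consecutive powers of $|\lambda|$. So Lemma \ref{converge} gives a constant $C$ such that, for all small $\rho$,
\[
n^+(C\rho)\le M_\rho(E\cap B(0,1))\le n^-(\rho/C).
\]
By part (i), $d^+=d^-$, and their common value $d$ is the box dimension of $E\cap B(0,1)$. The remaining assertions follow from Theorem \ref{general}.

\section{Cremer points: proof of Theorem \ref{cremer}}\label{cremerproof}

Let $f$ be a quadratic polynomial with a Cremer point of period $p$. Its Julia set $J$ is connected. By Theorem \ref{general}(ii), it suffices to show that $\ubox J=2$ and $d^-=2$.

\subsection{The upper box dimension}

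We sharpen the rotation argument of \cite[Section 6]{FS} by using a normal form. Let $e^{2\pi i\alpha}$ be the multiplier of the cycle, and fix $N\ge1$. Since $\alpha$ is irrational, there is a local holomorphic coordinate $w$, centred at the Cremer point, in which
\[
f^p(w)=e^{2\pi i\alpha}w+O(|w|^{N+1}).
\]
Let $q$ be a large denominator of a convergent of $\alpha$, and put $R=q^{-2/N}$. For $|w|\le R$ and $0\le j<q$, induction on $j$ shows that the orbit stays in $\{|w|\le2R\}$ and that
\[
|f^{pj}(w)-e^{2\pi ij\alpha}w|\lesssim jR^{N+1}\le R/q .
\]
The points $e^{2\pi ij\alpha}w$, $0\le j<q$, are $4\pi R/q$-dense in the circle of radius $|w|$. Since $J$ is a non-degenerate continuum containing $w=0$, it meets every such circle. By invariance, every point of $\{|w|\le R\}$ is within distance $\lesssim R/q$ of $J$. Hence $M_{R/q}(J)\gtrsim q^2$, where $R/q=q^{-1-2/N}$. Thus $\ubox J\ge2N/(N+2)$ for every $N$, and so $\ubox J=2$.

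\subsection{The postcritical dimension}

Say that a set $F$ is \emph{hairy along} a set $Y$ if, for every $\eta>0$ and all sufficiently small $r$, the set $F$ meets every ball $B(z,\eta r)$ with $\dist(z,Y)\le r$. If $J$ is hairy along $X\cap\C$, then $M_K^-(\rho)\gtrsim\rho^{-2}$ for every $K$, and so $d^-=2$.

Suppose first that $p=1$, so that $f$ is affinely conjugate to $P_\alpha$. A quadratic polynomial has at most one non-repelling cycle in $\C$. By the classification of Fatou components, the Fatou set of $P_\alpha$ is therefore the basin of infinity. Proposition \ref{thin} then says exactly that $J$ is hairy along $X\cap\C$.

If $p>1$, then $f$ has a quadratic-like renormalisation $f^p\colon U\to V$ about its critical point, whose filled Julia set contains a point of the Cremer cycle \cite{DH,Mil}. It is hybrid equivalent to a polynomial $P_\alpha$ with a Cremer fixed point. Let $\chi$ be the quasiconformal conjugacy, defined near $J(P_\alpha)$. For $1\le j\le p$, let $\chi_j$ be the composition of $\chi$ with the inverse of the conformal map $f^{p-j}\colon f^j(U)\to V$. Each $\chi_j$ maps $J(P_\alpha)$ into $J$, and the images of the finite postcritical set of $P_\alpha$ under $\chi_1,\dots,\chi_p$ cover $X\cap\C$. Quasiconformal maps are locally quasisymmetric, so they preserve hairiness along compact sets. Hence $J$ is hairy along $X\cap\C$ in this case too.

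In both cases $\low J=\min\{\ubox J,d^-\}=2$, which completes the proof.

\begin{thebibliography}{99}

\bibitem{AL} A. Avila and M. Lyubich. Hausdorff dimension and conformal measures of Feigenbaum Julia sets. \emph{J. Amer. Math. Soc.} 21 (2008), 305--363.

\bibitem{BT} Y. K. Bian and S. Y. Tan. Jordan boundaries and radial derivative estimates for quadratic Siegel disks. arXiv:2612.46913.

\bibitem{BC} X. Buff and A. Ch\'eritat. Quadratic Julia sets with positive area. \emph{Ann. of Math.} 176 (2012), 673--746.

\bibitem{CDY} D. Cheraghi, A. DeZotti and F. Yang. Dimension paradox of irrationally indifferent attractors. arXiv:2003.12340.

\bibitem{DU1} M. Denker and M. Urba\'nski. On Sullivan's conformal measures for rational maps of the Riemann sphere. \emph{Nonlinearity} 4 (1991), 365--384.

\bibitem{DU2} M. Denker and M. Urba\'nski. The capacity of parabolic Julia sets. \emph{Math. Z.} 211 (1992), 73--86.

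\bibitem{DH} A. Douady and J. H. Hubbard. On the dynamics of polynomial-like mappings. \emph{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 287--343.

\bibitem{DLi} D. Dudko and W. R. Lim. Uniform bounds for bubbles of neutral quadratic polynomials. arXiv:2609.15500.

\bibitem{DLL} D. Dudko, W. R. Lim and M. Lyubich. Rigidity of the attractor of neutral renormalization. arXiv:2609.37383.

\bibitem{DL} D. Dudko and M. Lyubich. Uniform a priori bounds for neutral renormalization. arXiv:2210.09280.

\bibitem{Fal} K. J. Falconer. Dimensions and measures of quasi self-similar sets. \emph{Proc. Amer. Math. Soc.} 106 (1989), 543--554.

\bibitem{Fr} J. M. Fraser. \emph{Assouad dimension and fractal geometry}. Cambridge Tracts in Mathematics 222, 2020.

\bibitem{FS} J. M. Fraser and L. Stuart. Assouad type dimensions of parabolic Julia sets. arXiv:2203.04943.

\bibitem{GHP} Y. Gao, P. Huang and W. Peng. External rays at quadratic Cremer points. arXiv:2612.46076.

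\bibitem{GS} J. Graczyk and S. Smirnov. Non-uniform hyperbolicity in complex dynamics. \emph{Invent. Math.} 175 (2009), 335--415.

\bibitem{Luu} J. Luukkainen. Assouad dimension: antifractal metrization, porous sets, and homogeneous measures. \emph{J. Korean Math. Soc.} 35 (1998), 23--76.

\bibitem{McM} C. T. McMullen. Self-similarity of Siegel disks and Hausdorff dimension of Julia sets. \emph{Acta Math.} 180 (1998), 247--292.

\bibitem{Mil} J. Milnor. Periodic orbits, external rays and the Mandelbrot set: an expository account. \emph{Ast\'erisque} 261 (2000), 277--333.

\bibitem{Prz} F. Przytycki. Lyapunov characteristic exponents are nonnegative. \emph{Proc. Amer. Math. Soc.} 119 (1993), 309--317.

\bibitem{QQ} J. Qiao and H. Qu. Arithmetic conditions for Julia sets to have positive area. arXiv:2608.24316.

\end{thebibliography}
\end{document}
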